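\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\bn}{\mathbf n}

\begin{document}
\title[Common periodic points of H\'enon maps]{Common periodic points of H\'enon maps, non-archimedean rigidity, and uniform bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
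We bound the common periodic points of two loxodromic polynomial automorphisms of $\C^2$ in terms of their degrees. Unless the maps share an iterate, the Zariski closure of these points has bounded degree. If one of the Jacobians has modulus different from $1$, their number is bounded; this was previously known along one-parameter families. The main step is the bigness of an adelic line bundle on the parameter space, which we obtain from a tower of function fields and two non-archimedean rigidity statements.

As a consequence, we bound the number of points with finite orbit under a non-elementary group of plane automorphisms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we ask how many periodic points two H\'enon maps can have in common. For rational maps on $\mathbb P^1$, a bound depending only on the degrees was conjectured by DeMarco, Krieger, and Ye \cite{DKY}, and it was recently proved by DeMarco--Mavraki \cite{DM} and Ji--Yap \cite{JY}. We prove the corresponding statement for automorphisms of the plane; see Theorems \ref{main} and \ref{finite}.

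\subsection{Key definitions}
A polynomial automorphism $f$ of $\A^2$ is {\bf loxodromic} if $\deg f^n$ grows exponentially, or equivalently if $f$ is conjugate to a composition of H\'enon maps. We write $\Per(f)$ for its set of periodic points and $\Jac(f)$ for its Jacobian determinant, a nonzero constant. Two maps {\bf share an iterate} if $f^a=g^b$ for some nonzero integers $a,b$. The degree of a Zariski-closed set is the sum of the degrees of its components.

\subsection{The main result}

\begin{theorem}\label{main}
Fix $D\geq2$. There exists $M=M(D)$ such that any two loxodromic automorphisms $f,g$ of $\C^2$ of degree at most $D$ satisfy one of the following.
\begin{enumerate}
\item We have $f^a=g^b$ for some integers with $0<|a|,|b|\leq M$.
\item The Zariski closure of $\Per(f)\cap\Per(g)$ is a proper subset of $\C^2$ of degree at most $M$.
\end{enumerate}
\end{theorem}

\subsection{Some consequences of Theorem \ref{main}}

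\begin{theorem}\label{finite}
Let $f,g$ be as in Theorem \ref{main}, with $|\Jac(f)|\neq1$. Then either $f$ and $g$ share an iterate, or
\[ \#\bigl(\Per(f)\cap\Per(g)\bigr)\leq M(D). \]
\end{theorem}

\begin{remark}
Dujardin and Favre \cite{DF} proved that two maps with a Zariski-dense set of common periodic points share an iterate, and they proved finiteness in the setting of Theorem \ref{finite}. Abboud and Zhang \cite{AZ} asked for a uniform bound. They obtained one for a pair of families over an algebraic curve, defined over a number field, when one family is dissipative; their bound depends on the families. Theorem \ref{finite} removes the restriction on the dimension of the parameter space, and Theorem \ref{main} has no hypothesis on the Jacobians.
\end{remark}

\begin{remark}
Curves do occur in Theorem \ref{main}(2). The diagonal contains infinitely many periodic points of the reversible map $f(x,y)=(x^2-y,x)$ \cite{DF}, and it is fixed pointwise by $\phi(x,y)=(x+(x-y)^2,y+(x-y)^2)$. So $f$ and $\phi f\phi^{-1}$ have infinitely many common periodic points, although they share no iterate by \cite{Lamy}.
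\end{remark}

We call a group of automorphisms {\bf non-elementary} if it contains two loxodromic elements that share no iterate.

\begin{corollary}\label{groups}
Fix $D\geq 2$. If a non-elementary group $\Gamma$ of automorphisms of $\C^2$ is generated by elements of degree at most $D$, then the number of points with finite $\Gamma$-orbit is bounded in terms of $D$.
\end{corollary}

\subsection{Proof ideas}
To a family of pairs $(f,g)$ over a base $S$ we attach an \emph{energy} $E\geq0$, an analogue of the pairing used in \cite{DKY}. It defines a nef adelic line bundle on $S$, and its height is small wherever there are many common periodic points. So the task is to show that this bundle is big.

We do so with the key idea of DeMarco and Mavraki \cite[\S5]{DM}. Choose a function $\sigma$ on $S$ and adjoin it to the field of constants. By induction, the bundle is big on the generic fiber of $\sigma$. If it is not big on $S$, there are small points over the function field of $\sigma$, and these produce a degenerate non-archimedean parameter lying over the pole of $\sigma$. A rigidity theorem excludes this, provided $\sigma$ was well chosen.

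In \cite{DM}, the function $\sigma$ is a multiplier, and the inputs are McMullen's theorem and the rigidity theorem of \cite{JY}. Neither is available here in the generality we need; see \cite{CDmult} for multiplier rigidity of H\'enon maps. We take $\sigma$ to be a coefficient of the maps or of a B\"ottcher expansion, and we prove the required rigidity directly. Section \ref{plane} applies the method to the plane and confines the common periodic points to a curve of bounded degree. Section \ref{curves} applies it to that curve. Both rest on Lemma \ref{annulus}, which detects good reduction from a single annulus.

\section{Normal forms and Green functions}

In this section we fix notation, recall the basic estimates, and prove two lemmas on the behavior of a Green function near its zero set.

\subsection{Ends}
An {\bf end} is a sequence $(y_n)_{n\in\Z}$ of polynomials on $\A^2$ such that $(y_0,y_{-1})$ is a coordinate system and
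\begin{equation}\label{rec}
y_{n+1}=P_n(y_n)-\delta_ny_{n-1}.
\end{equation}
Here $\delta_n\neq0$, the polynomial $P_n$ is monic of degree $d_n\geq2$ with no term of degree $d_n-1$, and the $(P_n,\delta_n)$ are periodic in $n$. Set $D_0=1$ and $D_{n+1}=d_nD_n$.

By Friedland--Milnor \cite[Theorem 2.6]{FM}, each loxodromic $f$ has an end $f^+$, of some period $m$, with $y_n\circ f=y_{n+m}$. The conjugacy class of $f$ determines the coefficients up to finitely many choices. The product of the $\delta_n$ over a period is $\Jac(f)$. Reversing the sequence and rescaling its terms gives an end $f^-$ for $f^{-1}$. We say $f$ is in {\bf normal form} if $(y_0,y_{-1})$ are the standard coordinates. Over a non-archimedean field, $f$ is {\bf good} if all $P_n$ have integral coefficients and all $|\delta_n|=1$.

\subsection{Green functions in families}
Throughout, $S$ is a geometrically irreducible affine variety over a number field, with a fixed closed embedding in an affine space. To {\bf shrink} $S$ is to replace it by an affine open subset of a finite cover.

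A {\bf geometric field} is an algebraically closed, spherically complete valued field with value group $\R$ that contains $\Qbar$ with the trivial valuation. Its residue characteristic is $0$. Every valued field extending the trivially valued $\Qbar$ embeds in one, and we extend scalars freely. A {\bf valued point} is a point $s\in S(\K)$, where $\K$ is either geometric or the field $\C_v$ at a place $v$ of the number field. Put
\[ \lambda(s)=\log^+\|s\|+c, \]
where $c=1$ at a sufficiently large finite set of places $v$, including the archimedean ones, and $c=0$ otherwise. The letter $C$ denotes positive constants depending only on the family.

Consider a family of ends over $S$, with the $\delta_n$ units. Its Green function, on the Berkovich plane over a valued point, is
\[ G=\lim_{n\to\infty}D_n^{-1}\log^+\max(|y_n|,|y_{n-1}|). \]
It is continuous, plurisubharmonic, and pluriharmonic where it is positive; see \cite{DF}. We write $G_f^\pm$ for the Green functions of $f^\pm$, and $K_f$ for their common zero set, which is the set of points with bounded orbit. If $f$ is good and in normal form, then $K_f$ is the unit polydisc.

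\begin{lemma}\label{estimates}
The following hold at every valued point, for $n\geq1$.
\begin{enumerate}
\item $\bigl|G-D_n^{-1}\log^+|y_n|\bigr|\leq C(\lambda+\log^+\|z\|)/D_n$.
\item If $D_nG>C(\lambda+\log^+\|z\|)$, then
\begin{equation}\label{bottcher}
|y_{n+1}/y_n^{d_n}-1|\leq e^{C\lambda}|y_n|^{-3/2}.
\end{equation}
In the non-archimedean case we then have $\log|y_n|=D_nG$.
\item On $K_f$ we have $\log^+|y_j|\leq C\lambda$ for all $j\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $z$ {\bf escapes at time $n$} if $|y_n|\geq|y_{n-1}|$ and $\log|y_n|>C\lambda$. For large $C$, equation \eqref{rec} shows that $z$ then escapes at all later times, that $|D_nG-\log|y_n||\leq C\lambda$, and that \eqref{bottcher} holds from the next step on. The same applies to the reversed sequence, which gives (3).

If $z$ does not escape at time $n$, then either $\log^+\max(|y_n|,|y_{n-1}|)\leq C\lambda$, or $z$ escapes backward and $|y_n|\leq|y_{n-1}|\leq|y_0|$. In both cases $\log^+|y_n|$ and $D_nG$ are at most $C(\lambda+\log^+\|z\|)$. Statements (1) and (2) follow.
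\end{proof}

\subsection{Boundary annuli}
Let $X\to\A^2$ be a morphism from an algebraic curve over a geometric field. A {\bf boundary annulus} for $G$ is an annulus $\{0<\log|t|\leq x_0\}$ in $X^\an$ on which $G=\gamma\log|t|$ for some $\gamma>0$.

\begin{lemma}\label{annulus}
If $G$ has a boundary annulus, then every $P_n$ has integral coefficients and every $|\delta_n|\leq1$.
\end{lemma}

\begin{proof}
Write $x=\log|t|$ and $N_i=\gamma D_i$. On each closed subannulus, $y_i$ is a unit of degree $N_i$ for large $i$. The residue characteristic is $0$, so by \eqref{bottcher} suitable roots $y_i^{1/N_i}$ converge to a coordinate on the whole annulus. We rename it $t$. Then $|y_i-t^{N_i}|\leq C e^{-N_ix_0/2}$ on the circle $x=x_0$, for large $i$.

By Cauchy's estimates there is $i_0$ such that, for $i\geq i_0$, each term of $y_i-t^{N_i}$ with exponent at least $-N_i/4$ is strictly smaller than $t^{N_i}$ throughout the annulus. Let $h_i(x)$ be the logarithm of the sup norm of $y_i$ on the circle $\log|t|=x$. For $i\geq i_0$ there is therefore $T_i\geq0$ such that:
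\begin{itemize}
\item $h_i(x)=N_ix$ for $x\geq T_i$;
\item on $(0,T_i)$, we have $h_i(x)>N_ix$ and $h_i'<-N_i/4$.
\end{itemize}
Moreover $T_i\to0$. We claim that $T_i=0$ for all large $i$.

If not, there are arbitrarily large $j$ with $T_{j+1}<T_j$. Fix one and put $x_1=T_{j+1}$. We prove by descending induction, for $i_0<i\leq j$, that
\begin{equation}\label{dominate}
T_i\geq T_j\quad\text{and}\quad d_ih_i>h_{i+1}\text{ on }(x_1,T_i).
\end{equation}
For $i=j$ this is clear, since $h_{j+1}=N_{j+1}x$ on that interval.

Assume \eqref{dominate} for $i$, and put $u_i=t\,dy_i/dt$. The dominant exponent of $y_i$ is never zero. So on each circle $|u_i|=|y_i|$, and $|y_i-c|=\max(|y_i|,|c|)$ for every constant $c$. In particular $|P_i'(y_i)u_i|\geq|y_i|^{d_i}$. On $(x_1,T_i)$, the identity
\[ u_{i+1}+\delta_iu_{i-1}=P_i'(y_i)u_i \]
and \eqref{dominate} give $|\delta_iu_{i-1}|=|P_i'(y_i)u_i|$. Hence
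\begin{equation}\label{slopes}
h_{i-1}'\leq h_i'<0\quad\text{on }(x_1,T_i).
\end{equation}
It follows that $T_{i-1}\geq T_i$. The function $d_{i-1}h_{i-1}-h_i$ is nonnegative at $T_i$ and strictly decreasing on $(x_1,T_i)$, so it is positive on that interval. It is also positive on $[T_i,T_{i-1})$, where $h_i=N_ix$. This completes the induction.

By \eqref{slopes}, we get $h_{i_0}'<-N_j/4$ on $(x_1,T_j)$. But $y_{i_0}$ is a rational function on $X$, so $h_{i_0}$ has bounded slopes. This is a contradiction for large $j$, and the claim is proved.

Finally, fix a large $j$ and write $P_j(Y)=Y^{d_j}+\sum_kp_kY^k$. The terms $p_ky_j^k$ and $\delta_jy_{j-1}$ have pairwise distinct dominant exponents. So on a general circle each of them is bounded by $|y_{j+1}-y_j^{d_j}|\leq e^{N_{j+1}x}$. Letting $x\to0$ gives $|p_k|\leq1$ and $|\delta_j|\leq1$.
\end{proof}

\subsection{Analytic boundaries over $\C$}
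The next lemma is a variant of the theorem of Cantat and Dujardin that slices of Julia sets are never smooth \cite{CDrig}. We include a proof, because we make no assumption on one side of the arc.

\begin{lemma}\label{smooth}
Let $G$ be the Green function of an end over $\C$, restricted to a holomorphic disc with coordinate $\zeta$. Then $G$ cannot equal $\Rea\zeta$ on the half-disc $\{\Rea\zeta\geq0\}$.
\end{lemma}

\begin{proof}
Suppose it does. Comparison with a harmonic majorant on the left half-disc shows that
\[ \beta=\limsup_{\zeta\to0,\ \Rea\zeta<0}G(\zeta)/|\Rea\zeta| \]
is finite. Choose $\zeta_\nu\to0$ realizing this limit, and multiples $n_\nu$ of the period with $D_{n_\nu}|\Rea\zeta_\nu|$ bounded away from $0$ and $\infty$. By Lemma \ref{estimates}(1), after passing to a subsequence, the functions
\[ y_{n_\nu+j}\bigl(i\operatorname{Im}\zeta_\nu+\zeta/D_{n_\nu}\bigr) \]
converge to entire functions $Y_j$ satisfying \eqref{rec}. The rescaled Green functions converge to a subharmonic function $\psi$ with $|\log^+|Y_j|-D_j\psi|\leq C$.

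On the right half-plane, $\psi=\Rea\zeta$. On the left, $\psi\leq\beta|\Rea\zeta|$ with equality at an interior point, so equality holds throughout. By \eqref{bottcher}, there are $c_j\neq0$ with
\[ Y_j=c_je^{D_j\zeta}+O(e^{-D_j\Rea\zeta/2})\quad\text{as }\Rea\zeta\to+\infty. \]
If $\beta>0$, the analogous expansion holds as $\Rea\zeta\to-\infty$. Liouville's theorem gives
\[ Y_j=c_je^{D_j\zeta}+c_j'e^{-\beta D_j\zeta}, \]
where $c_j'\neq0$ exactly when $\beta>0$.

Now compare frequencies, in units of $D_j$, in $\delta_jY_{j-1}=P_j(Y_j)-Y_{j+1}$. The largest non-integral frequency on the left is $1/d_{j-1}$. So $\beta\notin\Z$, and the largest non-integral frequency on the right is $d_j-1-\beta$. Thus $\beta=d_j-1-1/d_{j-1}$. Replacing $\zeta$ by $-\zeta/\beta$ gives the same formula for $1/\beta$. Hence $\beta=1$, a contradiction.
\end{proof}

\section{Energies and bigness}\label{energies}

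In this section we construct the energies, and we reduce the uniform bounds to local statements about them.

\subsection{Construction}\label{construction}
Let $X\to S$ have relative dimension $r$ and carry $r+1$ families of ends $(y_{i,n})_n$, for $i=0,\ldots,r$. We rescale $D_{i,n}$ and $G_i$ by mutually inverse rational constants, so as to be in one of the following two settings.

\emph{The planar setting.} Here $r=2$ and $X=S\times\A^2$, with coordinates $(x,y)$ of weights $(1,k)$. There are forms $\ell_0,\ell_1,\ell_2$, any two of which are a basis of $\langle x^k,y\rangle$, such that $y_{i,n}$ has leading form $\ell_i^{D_{i,n}}$ for $n\geq n_0-1$. Write $\ell_2=a\ell_0+b\ell_1$, with $a,b$ units on $S$.

\emph{The curve setting.} Here $r=1$, and $X$ is the complement of finitely many disjoint sections $q$ in a smooth projective family of irreducible curves. The ends are pulled back by finite maps to $S\times\A^2$. For $n\geq n_0-1$, the function $y_{i,n}$ has a pole of order $e_{i,q}D_{i,n}>0$ along $q$, with unit leading coefficient, and $\sum_qe_{i,q}=1$.

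In both settings, if $\log^+\|z\|>C\lambda$, then among any $r$ of the ends there is one for which $z$ escapes at time $n_0$, with $\log|y_{i,n_0}|\geq C^{-1}\log\|z\|$. In the plane this holds because any two of the $\ell_i$ have no common zero at infinity. On curves it holds because $y_{i,n_0}$ is a finite map and $y_{i,n_0-1}^2/y_{i,n_0}$ is regular at infinity.

Given $\bn=(n_i)$ with all $n_i\geq n_0$, choose a sufficiently divisible $N$ and put
\[ F_i=y_{i,n_i}^{N/D_{i,n_i}},\qquad D_\bn=\min_i D_{i,n_i}. \]
Any $r$ of the $F_i$ define a finite map to $S\times\A^r$. Its degree $\Delta$ is $kN^2$ in the planar setting and $N$ in the curve setting. Let $\chi_j\in\mathcal O(S)[T_0,\ldots,T_r]$ be the characteristic polynomial of $F_j$ over the other $F_i$. It is monic in $T_j$ and has total degree at most $2\Delta$.

For $t\geq0$, let $\Delta N\,I_j(\bn,t)$ be the logarithmic Mahler measure of $\chi_j$ on the torus of radius $e^{Nt}$. In the non-archimedean case this is the logarithm of the Gauss norm. Jensen's formula gives
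\begin{equation}\label{jensen}
I_j(\bn,t)=\int\max\bigl(D_{j,n_j}^{-1}\log|y_{j,n_j}|,\,t\bigr)\,d\mu ,
\end{equation}
where $\mu$ is the normalized pullback, by $(F_i)_{i\neq j}$, of the Haar measure or the Gauss point of the torus. The measure $\mu$ depends on neither $n_j$ nor $N$. By the previous observation on escape, it is supported where $\log^+\|z\|\leq C(\lambda+t)$.

All the $\chi_j$ define the same cycle, so they agree up to units on $S$. In the planar setting, $\chi_2$ has total degree $\Delta$ and top homogeneous part
\begin{equation}\label{top}
\prod_{\zeta^N=\xi^N=1}\Bigl(T_2-\bigl(a\zeta T_0^{1/N}+b\xi T_1^{1/N}\bigr)^N\Bigr)^k .
\end{equation}
Therefore
\begin{equation}\label{units}
I_2-I_0=\log|a|,\qquad I_2-I_1=\log|b| .
\end{equation}
In the curve setting, expanding $\chi_1$ at infinity shows that $I_1-I_0$ is a fixed rational combination of the logarithms of the leading coefficients of the $y_{i,n_0}$. In both cases the differences $I_j-I_{j'}$ are independent of $\bn$ and $t$.

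We can thus change the indices one at a time, using \eqref{jensen} for the index being changed. Lemma \ref{estimates} then has two consequences. First, $I_j(\bn,0)$ converges to a continuous function $E_j\geq0$, with
\begin{equation}\label{cauchy}
|E_j-I_j(\bn,0)|\leq C\lambda/D_\bn .
\end{equation}
Second, at a geometric point and for fixed $t>0$, the number $I_j(\bn,t)$ is independent of $\bn$ once $D_\bn$ is large. In the curve setting, $E_1=\int G_1\,dd^cG_0$.

An {\bf energy} is a function $E\geq0$ on valued points which is a positive rational combination of functions $E_j$, possibly for several collections of ends on the same $X$, plus a rational combination of functions $\log|u|$ with $u$ a unit on $S$.

Up to $C\lambda/N$, the function $I_j(\bn,0)$ is $(\Delta N)^{-1}$ times the logarithm of the largest coefficient of $\chi_j$, and one of these coefficients is $1$. By \eqref{cauchy}, an energy is therefore the Green function of a nef adelic line bundle on $S$ in the sense of Yuan and Zhang \cite{YZ}. Its height $h_E$ is the weighted sum of the local values of $E$.

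We use two results of \cite{YZ} about a nef adelic line bundle $\overline L$ whose geometric part is big.
\begin{enumerate}
\item[(YZ1)] Over a function field of one variable, if $\overline L$ has volume zero, then there is a generic sequence of points whose heights tend to $0$ \cite[Theorem 5.3.3]{YZ}.
\item[(YZ2)] Over a number field or a function field of one variable, for any Weil height $h$, there are $\epsilon,c>0$ with $h_{\overline L}\geq\epsilon h-c$ on a dense open set \cite[Theorem 5.3.7]{YZ}.
\end{enumerate}

\subsection{The tower of function fields}
We say that an energy $E$ is {\bf rigid} if the following holds. For every algebraically closed field $k\supset\Qbar$ and every irreducible closed $T\subset S_k$ of positive dimension, there is a nonconstant $\sigma\in\mathcal O(T)$ such that
\[ |\sigma(s)|>1\quad\Longrightarrow\quad E(s)>0 \]
for all points $s$ of $T$ over geometric fields in which $k$ is trivially valued. The next proof follows the induction of \cite[\S5]{DM}.

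\begin{proposition}\label{tower}
If $E$ is rigid, then its geometric part is big on $S$.
\end{proposition}

\begin{proof}
We show by induction on $\dim T$ that $E$ is big on $T$ over $k$, for all $k$ and $T$. There is nothing to prove in dimension $0$.

Let $\sigma$ be as in the definition, put $K=k(\sigma)$, and let $T_\sigma$ be the generic fiber of $\sigma$, a variety over $K$. The components of $T_\sigma$ over $\overline K$ are subvarieties of $S_{\overline K}$ of smaller dimension. By induction, the geometric part of $E$ on $T_\sigma/K$ is big. The volume of $E$ on $T/k$ is the arithmetic volume of $E$ on $T_\sigma$.

Suppose this volume is zero. By (YZ1) there is a generic sequence $s_n\in T_\sigma(\overline K)$ with $h_E(s_n)\to0$. By (YZ2), the Weil heights of the $s_n$ are bounded. Let $v$ be the pole of $\sigma$. Since $E$ and $\lambda$ are nonnegative at every place, there is a constant $B$ such that each $s_n$ has a conjugate over $v$ with $\lambda\leq B$ and $E\leq2h_E(s_n)$. The set $\{\lambda\leq B\}$ is compact in the Berkovich analytification of $T_\sigma$ at $v$. So it contains a point $s$ with $E(s)=0$. As $|\sigma(s)|>1$, this contradicts rigidity.
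\end{proof}

\subsection{From bigness to uniformity}
A point of $X_s$ is called {\bf periodic} if it is periodic for all of the maps whose ends are involved in $E$.

\begin{proposition}\label{uniform}
Suppose that $E$ is rigid and that $E>0$ on $S(\C)$. Then there are a dense open $U\subset S$ and an integer $M$ such that, for all $s\in U(\C)$, the periodic points of $X_s$ lie in a proper closed subset of degree at most $M$.
\end{proposition}

\begin{proof}
Let $h$ be the Weil height on $S$. By Proposition \ref{tower} and (YZ2), we have $h_E\geq\epsilon h-c$ on a dense open set $U$. If $h(s)$ is bounded, then half of the conjugates of $s$ lie in a fixed compact subset of $S(\C)$, on which $E$ has a positive minimum. After decreasing $\epsilon$, we therefore have
\begin{equation}\label{gap}
h_E(s)\geq\epsilon\,(h(s)+1)\quad\text{for all } s\in U(\Qbar).
\end{equation}

Fix $\bn$ and $N$, and let $s\in U(\Qbar)$. Suppose that the periodic points of $X_s$ lie in no proper closed subset of degree $M$, where $M$ is large in terms of $\bn$ and $N$. By Lemma \ref{estimates}(3), their images under $F=(F_i)_i$ have height at most
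\[ H=C(N/D_\bn)(h(s)+1). \]
At the parameter $s$, the polynomial $\chi_j$ is a power of an irreducible polynomial $\chi$, of degree $\kappa$ say. By the choice of $M$, a polynomial of degree at most $2\kappa$ vanishes at all of these images if and only if it is divisible by $\chi$.

The multiples of $\chi$ form a subspace whose dimension is at least a fixed proportion of the total dimension, and this subspace is cut out by evaluation at points of height at most $H$. By the absolute Siegel lemma \cite{RT}, it contains a nonzero polynomial of height at most $C\kappa(H+1)$. Gelfond's inequality gives $h(\chi)\leq C\kappa(H+1)$, and hence $h(\chi_j)\leq C\Delta(H+1)$.

Combining this with \eqref{cauchy} and the product formula, we obtain
\[ h_E(s)\leq C(h(s)+1)/D_\bn , \]
with $C$ independent of $\bn$. This contradicts \eqref{gap} when $D_\bn$ is large.

Finally, suppose the conclusion fails at a point of $U(\C)$. The failure is witnessed by finitely many points with prescribed periods. This is a constructible condition defined over $\Qbar$, so it also occurs at a point of $U(\Qbar)$.
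\end{proof}

\section{Common periodic points in the plane}\label{plane}

In this section we prove the following.

\begin{theorem}\label{planethm}
Fix $D\geq2$. There exists $M$ such that, for loxodromic $f,g$ of degree at most $D$, either $f^a=g^b$ with $0<|a|,|b|\leq M$, or $\Per(f)\cap\Per(g)$ lies in a curve of degree at most $M$.
\end{theorem}

\subsection{Three ends}
The automorphism group of $\A^2$ acts on its Bass--Serre tree; see \cite{Lamy}. The vertices are the spaces $\langle1,x\rangle$ and $\langle1,x,y\rangle$, where $(x,y)$ ranges over all coordinate systems, and adjacency is inclusion. The axis of $f$ runs through the vertices $\langle1,y_n\rangle$, so $f^\pm$ determine its two ends. Lamy proved that if the axes of $f$ and $g$ have a common end, then $f$ and $g$ share an iterate.

\begin{lemma}\label{three}
Suppose that $f$ and $g$ share no iterate. Then, after shrinking $S$, the ends $f^+,f^-,g^+$ are in the planar setting for suitable coordinates $(x,y)$. Moreover, if the form $\ell_i$ attached to $f^+$ or $f^-$ has $y$-coefficient $\beta_i\neq0$, then that end can be indexed so that $y_0$ is a multiple of $x$ and $y_1-\beta_iy$ is a polynomial in $x$.
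\end{lemma}

\begin{proof}
Consider the three rays leading to these ends from their center, which lies on the axis of $f$. Successive coordinates along a ray satisfy $z_{j+1}=P(z_j)+cz_{j-1}$ with $\deg P\geq2$.

Suppose the center is a three-dimensional space. We may write it as $\langle1,x,y\rangle$, with $x=y_0$ and $y=y_1$ for the end $f^+$. The rays begin with three pairwise independent linear forms, and the later coordinates have powers of these as leading forms. We take $k=1$.

Suppose the center is $\langle1,x\rangle$. The rays begin with coordinates $y+Q_i(x)$, where the differences of the $Q_i$ have degree at least $2$. Let $k$ be the least of these degrees. Change $y$ so that two of the polynomials are $0$ and $cx^k+\cdots$ with $c\neq0$. The third coordinate then has leading form $y+c'x^k$ with $c'\neq0,c$, or else a multiple of a power of $x$. All three have weight at least $2$, so again the later leading forms are powers of these. The last assertion is clear in both cases.
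\end{proof}

Let $S$ parameterize pairs $(f,g)$, with $f$ in normal form, whose generic member shares no iterate. Let $E$ be the sum of $E_0+E_1+E_2$ over the two triples $(f^+,f^-,g^+)$ and $(g^+,g^-,f^+)$.

\begin{lemma}\label{planeC}
We have $E>0$ on $S(\C)$.
\end{lemma}

\begin{proof}
The Mahler measure of a polynomial is at least that of its top homogeneous part. By \eqref{top}, this gives $E_2\geq m$, where $m$ is the logarithmic Mahler measure of $T_2-aT_0-bT_1$. By \eqref{units},
\[ E_0+E_1+E_2\geq3m-\log|a|-\log|b|. \]
We have $m\geq\max(0,\log|a|,\log|b|)$, and $m>0$ when $|a|=|b|=1$. So the right side is positive.
\end{proof}

\subsection{Non-archimedean rigidity}

\begin{proposition}\label{planerigid}
If $E(s)=0$ at a geometric point $s$, then $f$ is good and $g$ has integral coefficients.
\end{proposition}

\begin{proof}
We first work with one triple, and we put $G=\max(G_0,G_1,G_2)$. By \eqref{units}, we have $|a|=|b|=1$.

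\emph{Step 1: a relation between the three ends.} Fix $t>0$. Since $\chi_2$ has total degree $\Delta$, we have
\[ t\leq I_2(\bn,t)\leq t+I_2(\bn,0). \]
The middle term is eventually constant and the last term tends to $t$. So for large $\bn$, the Gauss norm of $\chi_2$ at radius $\rho=e^{Nt}$ is $\rho^\Delta$.

Consider a point where $\max(|F_0|,|F_1|)>\rho$. The equation $\chi_2(F)=0$ gives $|F_2|\leq\max(|F_0|,|F_1|)$. It also shows that the reduction of $(F_0:F_1:F_2)$ is a zero of the reduction of \eqref{top}. That is, this reduction lies on the curve parameterized by
\begin{equation}\label{param}
(u:v)\longmapsto\bigl(u^N:v^N:(\tilde au+\tilde bv)^N\bigr).
\end{equation}
The parameterization is birational, because the residue characteristic is $0$ and $\tilde a\tilde b\neq0$.

The three ends play symmetric roles. So the maximum defining $G$ is attained at least twice at every point where it is positive. Applying this to both triples gives
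\begin{equation}\label{sameK}
K_f=\{G_f^+=G_g^+=0\}=K_g .
\end{equation}

\emph{Step 2: vertical lines.} We now use the triple $(f^+,f^-,g^+)$. The $y$-coefficients of the $\ell_i$ satisfy $\beta_2=a\beta_0+b\beta_1$, so the maximum of the $|\beta_i|$ is attained twice. In particular it is attained by an end of $f$. Let $(y_n)$ be that end, indexed as in Lemma \ref{three}. On each line $\Lambda=\{x=c\}$, we have $G=\log|y_1|+o(1)$ at infinity.

Fix $\epsilon>0$. The set of $c\in\A^{1,\an}$ with $\min_\Lambda G\leq\epsilon$ is compact and nonempty. The projection to the $x$-axis is an open map, so $\min_\Lambda G=\epsilon$ at a boundary point of this set. After extending scalars, we fix such a line. Take $t<\epsilon$ and $\bn$ large, so that $G=N^{-1}\log\max_i|F_i|$ on $\Lambda$.

Let $\xi$ be the boundary point of a maximal closed disc in $\Lambda$ on which $G=\epsilon$. Then $G$ is not harmonic at $\xi$, so the reduction of $(F_0:F_1:F_2)$ at $\xi$ is nonconstant. By birationality of \eqref{param}, it factors through a nonconstant map $(u:v)$. Hence $dd^cG$ has mass $\deg(u:v)\geq1$ at $\xi$. The total mass on $\Lambda$ is $1$, so
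\[ G|_\Lambda=\max(\epsilon,\log|y_1-w|) \]
for some $w$. In particular, $G\leq\epsilon$ on the disc $\{x=c,\ |y_1-w|\leq1\}$.

The points $(c,w)\in\A^{2,\an}$ with this last property form a nonempty compact set, which decreases with $\epsilon$. After extending scalars again, we thus find such a disc on which $G=0$.

\emph{Step 3: good reduction.} On the line containing this disc, the Green function of $(y_n)$ vanishes on the disc and is asymptotic to $\log|y_1|$. By convexity it equals $\log^+|y_1-w|$, so it has a boundary annulus. By Lemma \ref{annulus}, the $P_n$ are integral and $|\delta_n|\leq1$.

It follows that $|y_n|\leq1$ on $K_f$ for all $n\in\Z$. Indeed, if $B=\sup_n|y_n|>1$ at a point of $K_f$, choose $n$ with $|y_n|^2>B$; then $|y_{n+1}|>B$, which is absurd.

In particular $|y_{-n}|\leq1$ on our disc. For large $n$, the function $y_{-n}$ is a polynomial in $y_1$ on this line, whose leading coefficient is, up to sign, a product of negative powers of all the $\delta_j$. So all $|\delta_j|=1$, and $f$ is good. By \eqref{sameK}, the map $g$ preserves the Berkovich unit polydisc, and therefore its coefficients are integral.
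\end{proof}

\subsection{Proof of Theorem \ref{planethm}}
The conjugacy of a generic member of a family to its normal form spreads out over an open set. By Noetherian induction, maps of degree at most $D$ are put in normal form by automorphisms of bounded degree. So we may assume that $f$ is in normal form. The pairs $(f,g)$ are then parameterized by their coefficients, and they form a constructible set defined over $\Qbar$.

By Noetherian induction again, it suffices to prove the statement on a dense open subset of each irreducible subvariety $S$. If the generic pair satisfies $f^a=g^b$, then so does every pair in $S$. Otherwise, shrink $S$ and form $E$ as above, keeping the map from $S$ to the space of coefficients quasi-finite.

On each positive-dimensional $T\subset S_k$, some coefficient $\sigma$ of $f$ or $g$ is nonconstant. By Proposition \ref{planerigid}, this $\sigma$ shows that $E$ is rigid. We conclude by Lemma \ref{planeC} and Proposition \ref{uniform}. \qed

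\section{Common periodic points on curves}\label{curves}

In this section we prove the following.

\begin{theorem}\label{curvethm}
Fix $D\geq2$. There exists $M$ such that, for loxodromic $f,g$ and an irreducible curve $Z\subset\C^2$, all of degree at most $D$, the set $Z\cap\Per(f)\cap\Per(g)$ is either infinite or has at most $M$ elements.
\end{theorem}

\subsection{Invariants}
Put $f$ and $g$ separately in normal form. The curve $Z$ then becomes a curve $Y\subset\A^2\times\A^2$ of bounded degree, on which both projections are closed embeddings. As before, it suffices to treat a dense open subset of an irreducible family of triples $(f,g,Y)$ over $S$. We may assume $\dim S>0$.

Let $X\to Y$ be the normalization, and index the ends $f^+,f^-,g^+,g^-$ by $0,1,2,3$. For the valuation at a puncture $q$ of the generic fiber, both maps are good and the generic point lies outside the unit polydiscs. Since pole orders are integers, this point escapes in both directions. After shrinking $S$, each pair of ends is therefore in the curve setting.

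Choose local parameters $t_q$ and units $u_{i,q}$ on $S$, with $u_{0,q}=1$, such that $y_{i,n}$ has leading term $(u_{i,q}/t_q)^{e_{i,q}D_{i,n}}$ at $q$. Define
\[ \omega_{i,q}=\lim_{n\to\infty}\frac1{e_{i,q}D_{i,n}}\frac{dy_{i,n}}{y_{i,n}},\qquad \eta_{i,q}=\omega_{i,q}-\omega_{0,q}. \]
The limit exists $t_q$-adically. At each valued point it also converges to an analytic form on $\{G_i>0\}$, by \eqref{bottcher}. Let $m_{i,q}\in\{1,2,\ldots,\infty\}$ be the order of vanishing of $\eta_{i,q}/(dt_q/t_q)$ at the generic point of $S$.

Let $z_1,\ldots,z_4$ be the coordinates on $\A^2\times\A^2$. The {\bf invariants} of a triple are the coefficients of the two normal forms, together with the coefficients of the norm of $W-\sum_j\xi_jz_j$ under $y_{0,n_0}:X\to\A^1$. Here $W$ and the $\xi_j$ are indeterminates, and $n_0$ is large. The invariants determine the triple, so we may assume that they define a quasi-finite map on $S$.

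We say that the Green functions are {\bf proportional} at a valued point if the four $G_i$ have the same zero set in $X^\an$, and their ratios are constant on each component of its complement. By the maximum principle, each component contains a puncture $q$. On that component we then have $G_i/e_{i,q}=G_0/e_{0,q}$. In particular, proportionality implies $|u_{i,q}|=1$, and it implies that the ratios of the $G_i$ lie in a fixed finite set.

\begin{lemma}\label{integral}
Suppose that the Green functions are proportional at a geometric point. If $G_0$ has a boundary annulus, or if one of $f,g$ is good, then all invariants have absolute value at most $1$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is good, and write $y_n=y_{0,n}$ and $n=n_0$. At a point of $X^\an$ with $|y_{n-1}|>\max(1,|y_n|)$, we would have
\[ G_0\leq D_{0,n}^{-1}\log|y_{n-1}|\quad\text{and}\quad G_1\geq C^{-1}\log|y_{n-1}|. \]
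For $n_0$ large, this contradicts proportionality. So there is no such point, and
\begin{equation}\label{model}
G_0=D_{0,n_0}^{-1}\log^+|y_{0,n_0}|\quad\text{on }X^\an .
\end{equation}
This function has a boundary annulus. The same argument applies if $g$ is good.

In every case, then, there is a boundary annulus, and by proportionality it is one for all four $G_i$. Apply Lemma \ref{annulus} to the four ends. Since $\Jac(f)\Jac(f^{-1})=1$, all the $\delta_n$ of $f$ are units, and likewise for $g$. So both maps are good. By \eqref{model}, all $G_i$ vanish where $|y_{0,n_0}|\leq1$, and hence all $|z_j|\leq1$ there. The norm therefore has integral coefficients.
\end{proof}

\subsection{The energy}
For each $i\geq1$, choose one rational number $c$ strictly between each two consecutive distinct values of $e_{0,q}/e_{i,q}$, and set
\[ E=\sum_{i=1}^3\Bigl(\int G_i\,dd^cG_0+\int G_0\,dd^cG_i+\sum_c\int G_0\,dd^c\max(G_0,cG_i)\Bigr). \]
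Green's formula shows that the last integral equals
\[ \int\max(G_0,cG_i)\,dd^cG_0=c\int G_i\,dd^cG_0, \]
up to a fixed rational combination of the $\log|u_{i,q}|$. So $E$ is an energy. We refer to \cite{Thuillier} for potential theory on Berkovich curves.

\begin{lemma}\label{proportional}
If $E(s)=0$, then the Green functions are proportional at $s$.
\end{lemma}

\begin{proof}
The boundary of the compact set $\{G_0=0\}$ lies in the support of $dd^cG_0$. So $G_i$ vanishes on this boundary, and hence on the whole set by the maximum principle. By symmetry, the zero sets coincide.

On a component $\Omega$ of their complement, the functions $G_0$, $cG_i$, and $\max(G_0,cG_i)$ are all harmonic. So one of the first two dominates the other throughout $\Omega$. This holds for each $c$, so all punctures $q$ in $\Omega$ have the same ratio $e_{0,q}/e_{i,q}$. Then $G_0/e_{0,q}-G_i/e_{i,q}$ is bounded and harmonic on $\Omega$ with zero boundary values, so it vanishes.
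\end{proof}

\subsection{When some $\eta_{i,q}$ is nonzero}
Choose $(i,p)$ minimizing $m_{i,q}/e_{0,q}$, and put $m=m_{i,p}$ and $e=e_{0,p}$. Write
\[ \eta_{i,p}=(\alpha\,t_p^m+\cdots)\,dt_p/t_p , \]
and shrink $S$ so that $\alpha$ is a unit. The function $\alpha$ plays the role that multipliers play in \cite{DM}.

\begin{proposition}\label{nonexact}
In this case $E$ is rigid, and $E>0$ on $S(\C)$.
\end{proposition}

\begin{proof}
Suppose $E(s)=0$ at a complex point. Differentiating $G_i/e_{i,p}=G_0/e_{0,p}$ near $p$ gives $\eta_{i,p}=0$, which contradicts $\alpha(s)\neq0$.

Now let $T\subset S_k$ have positive dimension. If some $u_{j,q}$ is nonconstant on $T$, take it as $\sigma$; this works by Lemma \ref{proportional}. So assume that all $u_{j,q}$ are constant on $T$. We claim that, at a geometric point $s$ of $T$ with $E(s)=0$,
\begin{equation}\label{schwarz}
|\alpha|\leq1,\quad\text{and if }|\alpha|=1\text{ then }G_0\text{ has a boundary annulus.}
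\end{equation}
Given the claim, we take $\sigma=\alpha$ if $\alpha$ is nonconstant on $T$. Otherwise $|\alpha|=1$, and by Lemma \ref{integral} we may take $\sigma$ to be any nonconstant invariant.

To prove \eqref{schwarz}, let $\Omega$ be the component of $\{G_0>0\}$ containing $p$, and let $\Omega_\epsilon$ be the component of $\{G_0>\epsilon\}$ containing $p$. We include the punctures in these sets. Put
\[ R_n=y_{i,n}^A/y_{0,n}^B,\quad\text{where } Ae_{i,p}D_{i,n}=Be_{0,p}D_{0,n}=N . \]
By proportionality, $|R_n|=1$ on $\Omega_\epsilon$ for large $n$. If $R_n$ is nonconstant, its image is open and connected, so it lies in one residue class. Hence $|R_n/R_n(p)-1|<1$ on $\Omega_\epsilon$. The value of $R_n$ at a puncture $q\in\Omega_\epsilon$ is a power of $u_{i,q}$. It lies in the trivially valued field $k$, so it equals $R_n(p)$.

By \eqref{bottcher}, the functions $N^{-1}\log(R_n/R_n(p))$ converge to an analytic function $w$ on $\Omega$, with $|w|<1$. This function vanishes at each puncture $q\in\Omega$, and near $q$ its differential is a nonzero rational multiple of $\eta_{i,q}$. So $w$ has order at least $m_{i,q}$ at $q$, and $w=(\alpha/m)t_p^m+\cdots$ at $p$. By the choice of $(i,p)$, the function
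\[ \psi=\log|w|+(m/e)G_0 \]
is subharmonic on $\Omega$, including at the punctures. Its upper limit at the boundary is at most $0$, and its value at $p$ is $\log|\alpha|$. The maximum principle gives $|\alpha|\leq1$.

If $|\alpha|=1$, then $\psi=0$ on $\Omega$, so all slopes of $G_0$ in $\Omega$ lie in $(e/m)\Z$. Follow a path from $p$ along which $G_0$ strictly decreases. By harmonicity, the path can be continued as long as $G_0>0$. Its slopes are bounded away from zero, so it reaches a point where $G_0=0$. Its final segment is the skeleton of an annulus. Along this segment $G_0$ is convex with slopes in a discrete set, so it is affine near the endpoint. A subharmonic function that is affine on the skeleton of an annulus factors through the retraction to the skeleton. We have found a boundary annulus.
\end{proof}

\subsection{When all $\eta_{i,q}$ vanish}

\begin{proposition}\label{exact}
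If all $\eta_{i,q}$ vanish and $\dim S>0$, then for every $s\in S(\C)$ the curve $Y_s$ contains infinitely many periodic points of $f\times g$.
\end{proposition}

\begin{proof}
\emph{Step 1: the $u_{i,q}$ are constant.} Take a complex or geometric point of $S$. Let $\Omega$ be the component of $\{G_0>0,\ G_i>0\}$ containing $q$. By the identity theorem, $\omega_{i,q}=\omega_{0,q}$ on $\Omega$. In the geometric case, the slopes of the Green functions are the residues of these forms. So in both cases
\begin{equation}\label{difference}
G_i/e_{i,q}-G_0/e_{0,q}=\log|u_{i,q}|\quad\text{on }\Omega .
\end{equation}

Suppose that $|u_{i,q}|>1$ at a complex point. On the nonempty boundary of $\Omega$ we then have $G_0=0$, while $G_i$ is a positive constant. So $\Omega$ is bounded by arcs of a level set of the harmonic function $G_i$. Near a regular point of such an arc, \eqref{difference} shows that $G_0$ is the real part of a local coordinate on one side. This contradicts Lemma \ref{smooth}. The case $|u_{i,q}|<1$ is symmetric. Thus $|u_{i,q}|=1$ on $S(\C)$, and $u_{i,q}$ is constant.

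By \eqref{difference}, the Green functions are now proportional at every geometric point.

\emph{Step 2: producing periodic points.} Let $T\subset S_\C$ be an irreducible curve through a point that is generic over $\Qbar$. We work over $\C(T)$. If $f$ or $g$ were constant along $T$, then by Lemma \ref{integral} all invariants would be integral at every place of $\C(T)$. They would then be constant, which is impossible. So neither map is isotrivial.

Let $Z$ be the first projection of $Y$, let $d=D_m$ be the degree of $f$, and suppose $z\in Z\cap f^{-n}(Z)$. At every place, proportionality on $Z$ gives
\[ G_0(z)=d^{-n}G_0(f^nz)\leq Cd^{-n}G_1(f^nz)=Cd^{-2n}G_1(z)\leq C^2d^{-2n}G_0(z). \]
For large $n$, all four Green functions therefore vanish at the corresponding point of $Y$, at every place. Gauthier and Vigny \cite{GV} proved that, for a non-isotrivial composition of H\'enon maps over the function field of a complex curve, points of canonical height zero are periodic. So this point of $Y$ is periodic for $f\times g$.

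Let $Q$ be an equation for $Z$. A loxodromic map has no periodic curves. So the divisor $\{Q\circ f^n=0\}$ in $X$ is quasi-finite over $S$, and each of its components dominates $S$. Periodicity with a given period is a closed condition. Hence, for every $s\in S(\C)$ and all large $n$, every point of $Z_s\cap f_s^{-n}(Z_s)$ gives a periodic point of $Y_s$.

\emph{Step 3: there are infinitely many.} Using \eqref{rec}, write $Q$ as a linear combination of monomials $\prod_jy_j^{a_j}$ with $0\leq a_j<d_j$. After composing with $f^n$ for large $n$, distinct monomials have distinct pole orders at each puncture. So the degree of $Q\circ f^n$ on $X_s$ tends to infinity.

On the other hand, for a germ of biholomorphism $\phi$ and curve germs $Z',Z''$, the finite intersection multiplicities of $\phi^j(Z')$ with $Z''$ are bounded independently of $j$. This is Arnold's theorem, in the form proved by Seigal and Yakovenko \cite{SY}. So the multiplicity of $Z_s\cap f_s^{-n}(Z_s)$ at a given periodic point is bounded in $n$. These intersections therefore cannot stay in a finite set.
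\end{proof}

\subsection{Proof of Theorem \ref{curvethm}}
If some $\eta_{i,q}$ is nonzero, then Propositions \ref{nonexact} and \ref{uniform} bound the number of periodic points on a dense open subset of $S$. If all of them vanish, then Proposition \ref{exact} shows that there are infinitely many at every parameter. Noetherian induction completes the proof. \qed

\section{Proofs of Theorem \ref{main} and its consequences}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{planethm}, either (1) holds or the common periodic points lie on a curve of degree at most $M_1=M_1(D)$. By Theorem \ref{curvethm}, each component of this curve either lies in their Zariski closure or contains at most $M_2=M_2(D)$ of them. So the closure has degree at most $M_1+M_1M_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
By \cite[Theorem A]{DF}, if an algebraic curve contains infinitely many periodic points of $f$, then $|\Jac(f)|=1$. So the closure in Theorem \ref{main}(2) contains no curve, and its degree is its cardinality.
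\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
If all generators and all products of two generators fixed a vertex of the Bass--Serre tree, then $\Gamma$ would contain no loxodromic element. So $\Gamma$ contains a loxodromic $f$ of degree at most $D^2$. By Lamy's theorem and the hypothesis, some generator $\gamma$ does not preserve the axis of $f$. Then $g=\gamma f\gamma^{-1}$ has degree at most $D^4$ and shares no iterate with $f$.

By Theorem \ref{main}, the points with finite $\Gamma$-orbit lie on a curve $Z$ of degree at most $M=M(D^4)$. They form an $f$-invariant set, so they lie in
\[ Z\cap f(Z)\cap\cdots\cap f^M(Z). \]
This intersection is finite, because $Z$ has at most $M$ components and $f$ has no periodic curve. B\'ezout's theorem bounds its cardinality in terms of $D$.
\end{proof}

\end{document}
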